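# The contact process on an amenable transitive graph has no intermediate phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical values for global and local survival of the contact process coincide on every amenable quasi-transitive graph. This answers, for the critical values, the amenable half of a question in Lyons's 2000 survey. The result holds for all symmetric, invariant, summable infection rates, and on all countable amenable groups. It follows that every supercritical process in this class has exactly two extremal stationary distributions. The proof uses no block construction. It is a nonlinear version of an argument of Berestycki, Coville and Vo, in which symmetry and small boundaries turn a bounded subsolution into a compactly supported one.

## 1. Introduction

In the contact process on a countable set $V$, each infected site recovers at rate $1$, and an infected site $x$ infects $y$ at rate $\lambda K(x,y)$. In the classical case, $K$ is the adjacency matrix of a graph. Write $\xi_t^A$ for the set infected at time $t$ when $A$ is infected at time $0$.

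The process *survives* if, with positive probability, $\xi_t^x\ne\emptyset$ for all $t$. It *survives locally* if, with positive probability, $x\in\xi_t^x$ at arbitrarily large times. Let $\lambda_1\le\lambda_2$ be the corresponding critical values. The interval $(\lambda_1,\lambda_2)$ is the *intermediate*, or *weak survival*, phase.

### Previous results

On $\mathbb Z^d$, the equality $\lambda_1=\lambda_2$ follows from the work of Bezuidenhout and Grimmett [5]; see [13, Part I]. Their block construction, extended to other finite-range systems by Bezuidenhout and Gray [4], relies on Euclidean geometry. On regular trees of degree at least three, $\lambda_1<\lambda_2$, by Pemantle [15] and Liggett [12].

Lyons [14, §1] observed that fundamental results on $\mathbb Z^d$ were unknown for amenable transitive graphs. He wrote: "It might be that weak survival is impossible iff the transitive graph is amenable." The analogous statement is true for branching random walk [19], where particles do not interact. For unoriented percolation, the amenable half follows from the Burton–Keane argument [7], which does not carry over to oriented paths.

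For the contact process on general transitive graphs, Aizenman and Jung [2] proved sharpness of the transition at $\lambda_1$. Swart [20] proved that on nonamenable groups survival implies exponential growth, and that the critical process dies out. He also questioned whether amenability is the right dividing line, pointing to the lamplighter group. To my knowledge, $\lambda_1=\lambda_2$ had not been proved for any of the classes of groups of polynomial growth, of intermediate growth, or amenable of exponential growth.

### New results

We work in either of two settings.

- **Graphs.** $V$ is the vertex set of an infinite, connected, locally finite, amenable graph, and $\Gamma$ is a group of automorphisms with finitely many orbits. Amenable means that $\inf|\partial\Lambda|/|\Lambda|=0$ over finite nonempty $\Lambda\subset V$.
- **Groups.** $V=\Gamma$ is a countably infinite amenable group, acting on itself by left multiplication.

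The kernel $K\ge0$ vanishes on the diagonal and satisfies
$$K(x,y)=K(y,x)=K(gx,gy)\quad(g\in\Gamma),\qquad \sum_yK(x,y)<\infty .$$
It is irreducible, meaning that the pairs with $K(x,y)>0$ connect $V$. Hence $\lambda_1$ and $\lambda_2$ do not depend on the starting site.

**Theorem 1.** *In both settings, $\lambda_1=\lambda_2$. In particular, this holds for the nearest-neighbour contact process on every amenable quasi-transitive graph.*

Let $\bar\nu$ be the upper invariant measure, the limiting law of $\xi_t^V$.

**Corollary 2.** *Let $\lambda>\lambda_1$.*

*(a) For finite $A$, almost surely on survival, every finite set is contained in $\xi_t^A$ at arbitrarily large times.*

*(b) Every stationary distribution, whether or not it is $\Gamma$-invariant, is a convex combination of $\delta_\emptyset$ and $\bar\nu$.*

*(c) If $V$ is a graph of exponential growth, then $\lim_{t\to\infty}t^{-1}\log\max_x\mathbb E|\xi_t^x|>0$.*

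Part (c) confirms Swart's prediction for groups such as the lamplighter, away from the critical point. With his results, it answers Problem 6 of [20, §1.5] for symmetric finite-range rates and $\lambda>\lambda_1$.

Symmetry cannot be dropped from Theorem 1: the one-sided process on $\mathbb Z$ survives for large $\lambda$ but never survives locally. We do not determine the behaviour at the single value $\lambda=\lambda_1$, and we do not treat the nonamenable half of Lyons's question.

### The idea of the proof

Berestycki, Coville and Vo [3, Theorem 1.2] study operators $\varphi\mapsto\int K(\cdot,y)\varphi(y)\,dy+a\varphi$ with symmetric $K$. They show that a bounded nonnegative subsolution can be exchanged for a compactly supported one, with an arbitrarily small loss in the spectral parameter. They truncate to a large set with negligible boundary, and use symmetry through the Rayleigh quotient.

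We follow the same plan. Our compactly supported subsolution is a finite set $F$ such that an infection started at *any* point of $F$ tends to be found in $F$ at later times (Lemma 7). The contact process is nonlinear, so we replace the Rayleigh quotient by self-duality and a greedy ordering.

We assume $\lambda_1<\lambda_2$ and reach a contradiction in four steps.

1. Below $\lambda_2$, infections started at one site at distant times are nearly independent. This gives a substitute for the branching property (§3).
2. With a mass transport argument, this makes extinction from a large set exponentially unlikely (§4).
3. Symmetry and amenability then produce the set $F$ (§5).
4. The branching property shows that the infection returns to $F$ forever (§6).

The change of measure in §3 adapts Vanneuville's stochastic comparison [21] for the ghost field of Aizenman and Barsky [1]. Applying it to a single time-line is in the spirit of Hutchcroft and Pan [10]. In §4 we count pivotal marks by conditioning on a cluster, as in Duminil-Copin and Tassion [9]. Proposition 6 is an oriented relative of supercritical sharpness for percolation [8], which we do not use.

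## 2. Preliminaries

### Geometry

Give $V$ the graph metric or, in the group setting, a left-invariant metric with finite balls. Write $B_R(x)$ for closed balls and $v(R)=\max_x|B_R(x)|$. By amenability, for all $R,\varepsilon>0$ there is a finite nonempty $\Lambda$ with
$$|\{x\in\Lambda:B_R(x)\not\subset\Lambda\}|\le\varepsilon|\Lambda|.\tag{1}$$

In the graph setting, replace $\Gamma$ by its closure under pointwise convergence. This changes neither the orbits nor the invariance of $K$. By the theorem of Soardi–Woess [18] and Salvatori [16], a closed quasi-transitive automorphism group of an amenable graph is unimodular. The Haar measure of a vertex stabilizer therefore depends only on the orbit. So we can normalize the Haar measure $m$ and choose $D<\infty$ such that
$$1\le m\{g\in\Gamma:gx=y\}\le D\qquad\text{whenever }y\in\Gamma x.\tag{2}$$
In the group setting, $m$ is counting measure.

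For finite $A\subset V$, put
$$\|A\|=\min_{x\in V}|A\cap\Gamma x|.$$
In the transitive case, $\|A\|=|A|$.

### The graphical representation

Each line $\{x\}\times\mathbb R$ carries independent Poisson *marks*: recoveries at rate $1$, and arrows to each $y$ at rate $\lambda K(x,y)$. An arrow is located at its tail. We denote the law by $\mathbb P_\lambda$, or by $\mathbb P$ when $\lambda$ is fixed.

A *path* is a right-continuous function $\gamma:[s,t]\to V$ with finitely many jumps. It is *open* if, for every $r\in(s,t]$, there is no recovery at $(\gamma(r-),r)$, and any jump at time $r$ follows an arrow. Write $(x,s)\to(y,t)$ if an open path joins these points. Then
$$\xi_t^A=\{y:(x,0)\to(y,t)\text{ for some }x\in A\}.$$
The process *restricted to* $W\subset V$ uses only paths in $W$. Set
$$\theta(\lambda)=\min_x\mathbb P_\lambda(\xi_t^x\neq\emptyset\text{ for all }t).$$
This is positive for $\lambda>\lambda_1$, by irreducibility and the finiteness of the number of orbits.

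An event is *increasing* if it is preserved by adding arrows and deleting recoveries. A *path event at $(x,s)$* is an event of the form "some open path starting at $(x,s)$ belongs to $\Pi$", where $\Pi$ is a deterministic Borel set of paths. Path events at $(x,s)$ are increasing and depend only on marks after time $s$.

We use five standard facts; see [11, 13] for background.

**Harris's inequality.** Two bounded increasing functions are positively correlated, and so are two bounded decreasing functions.

**Self-duality.** Since $K$ is symmetric, time reversal gives
$$\mathbb P(\xi_t^A\cap B\ne\emptyset)=\mathbb P(\xi_t^B\cap A\ne\emptyset).\tag{3}$$
The same holds for the process restricted to any $W$.

**Non-explosion.** For finite $A$, comparison with a Yule process shows that $\xi^A$ has finitely many jumps in bounded time. Thus, for fixed $t$,
$$\lim_{R\to\infty}\min_x\mathbb P\big(\xi_s^x\subset B_R(x)\text{ for all }s\le t\big)=1.\tag{4}$$

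**Recurrence.** Let $F$ and $B$ be finite. Almost surely, if $\xi_t^A$ meets $F$ at arbitrarily large times, then it contains $B$ at arbitrarily large times. This follows from the conditional Borel–Cantelli lemma, since $\min_{y\in F}\mathbb P(B\subset\xi_1^y)>0$.

**Splicing.** Let $\omega,\omega'$ be independent configurations with the same law, and let $A$ be finite. Their *splice along $A$* is the configuration $\omega''$ that uses the marks of $\omega$ on
$$\{(y,r):r>0,\ y\in\xi_{r-}^A(\omega)\}$$
and the marks of $\omega'$ elsewhere. The displayed set is predictable, so the mark processes of $\omega''$ have the same deterministic compensators as those of $\omega$, and have no common jumps. By Watanabe's characterization of Poisson processes [6, Chapter II], $\omega''$ has the same law as $\omega$. The open paths starting from $A\times\{0\}$ are the same in $\omega$ and $\omega''$, because they are determined by the marks on the displayed set.

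## 3. A branching property below $\lambda_2$

For independent copies $\xi^x$ and $\tilde\xi^x$, define
$$\iota(t)=\max_x\mathbb P\big(\xi_{t+s}^x\cap\tilde\xi_s^x\ne\emptyset\text{ for some }s\ge0\big).$$

**Lemma 3.** *If $0<\lambda<\lambda_2$, then $\iota(t)\to0$ as $t\to\infty$. Moreover, if $\mathcal E$ and $\mathcal E'$ are path events at $(x,s)$ and $(x,s+t)$, then*
$$\mathbb P(\mathcal E\cap\mathcal E')\le\mathbb P(\mathcal E)\mathbb P(\mathcal E')+\iota(t).\tag{5}$$

*Proof.* There are finitely many orbits, so it suffices to prove the convergence for one site $o$. Choose $\mu\in(\lambda,\lambda_2)$ and put $\beta=\sqrt{\lambda/\mu}<1$. For $h>0$ and finite $A$, define
$$\ell^A=\int_0^\infty\mathbf 1\{o\in\xi_t^A\}\,dt,\qquad q(A)=\mathbb E_\mu e^{-h\ell^A}>0,\qquad W=\{y:q(\{y\})\ge\beta\}.$$

*Step 1: the process rarely leaves $W$.* Since $\mu<\lambda_2$, we have $\ell^o<\infty$ almost surely under $\mathbb P_\mu$. Hence
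$$\varepsilon_h:=\frac{1-q(\{o\})}{1-\beta}\longrightarrow0\qquad(h\downarrow0).$$
Take $h$ small enough that $\varepsilon_h<1$, so that $o\in W$.

If $A\not\subset W$, then $q(A)<\beta$ by monotonicity. The strong Markov property at the first time $\xi^o$ leaves $W$ gives
$$1-q(\{o\})\ge(1-\beta)\,\mathbb P_\mu(\xi_t^o\not\subset W\text{ for some }t).$$
By monotonicity in the infection rate,
$$\mathbb P_\lambda(\xi_t^o\not\subset W\text{ for some }t)\le\varepsilon_h.\tag{6}$$

*Step 2: the restricted process has a finite Green function.* Let $\zeta$ be the process with parameter $\lambda$, restricted to $W$ and started from $o$. Put $\tau(t)=\mathbb P(o\in\zeta_t)$.

Consider the probability measure
$$d\mathbb Q=\frac{e^{-h\ell^o}}{q(\{o\})}\,d\mathbb P_\mu .$$
Its density up to time $t$ is
$$\exp\Big(-h\int_0^t\mathbf 1\{o\in\xi_s^o\}\,ds\Big)\frac{q(\xi_t^o)}{q(\{o\})}.$$
So $\mathbb Q$ is a Doob transform. Under it, $\xi^o$ is a non-explosive Markov chain in which the rate of each jump $A\to B$ is multiplied by $q(B)/q(A)$.

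We have $\ell^{A\cup\{y\}}\le\ell^A+\ell^y$. Harris's inequality therefore gives
$$q(A\cup\{y\})\ge q(A)\,q(\{y\})\ge\beta q(A)\qquad(y\in W).$$
Thus, under $\mathbb Q$ and in state $A$, a healthy site $y\in W$ is infected at rate at least $\beta\mu\sum_{x\in A}K(x,y)$. An infected site of $W$ recovers at rate at most $1/\beta$.

Since $\beta\mu=\lambda/\beta$, the standard monotone coupling shows that this chain dominates $(\zeta_{t/\beta})_{t\ge0}$. Consequently,
$$\beta\int_0^\infty\tau(t)\,dt\le\mathbb E_{\mathbb Q}\ell^o=\frac{\mathbb E_\mu[\ell^oe^{-h\ell^o}]}{q(\{o\})}\le\frac1{h\,q(\{o\})}<\infty.\tag{7}$$

*Step 3: reflection.* Let $\tilde\zeta$ be an independent copy of $\zeta$. By self-duality in $W$ and the Markov property,
$$\mathbb P(\zeta_{t+s}\cap\tilde\zeta_s\ne\emptyset)=\tau(t+2s).$$
Once the two copies share a site, they keep sharing it until one of them recovers there, which takes mean time $1/2$. Hence
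$$\mathbb P(\zeta_{t+s}\cap\tilde\zeta_s\ne\emptyset\text{ for some }s\ge0)\le2\int_0^\infty\tau(t+2s)\,ds=\int_t^\infty\tau(r)\,dr.$$
An unrestricted process that never leaves $W$ coincides with the restricted one. By (6), the meeting probability for two unrestricted copies is at most $2\varepsilon_h+\int_t^\infty\tau$. Let $t\to\infty$, using (7), and then let $h\downarrow0$. This proves that $\iota(t)\to0$.

*Step 4: proof of (5).* We may take $s=0$. Let $\omega''$ be the splice of $\omega,\omega'$ along $\{x\}$. Then $\omega''\in\mathcal E$ exactly when $\omega\in\mathcal E$.

Outside an event of probability at most $\iota(t)$, the infection from $(x,0)$ in $\omega$ never meets the infection from $(x,t)$ in $\omega'$. In that case the open paths from $(x,t)$ are the same in $\omega'$ and $\omega''$. Therefore
$$\mathbb P(\omega''\in\mathcal E\cap\mathcal E')\le\mathbb P(\omega\in\mathcal E,\ \omega'\in\mathcal E')+\iota(t),$$
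which is (5). ∎

The next lemma will be used twice. Its constants do not depend on the events involved.

**Lemma 4 (restarting).** *Let $0<\lambda<\lambda_2$ and $p\in(0,1]$. There are integers $L,N\ge1$ with the following property. Let $x\in V$, $F\subset V$ and $M\in\mathbb N$, and suppose that:*

*(i) with probability at least $p$, the set $\xi_{jL}^x$ meets $F$ for at least $N$ values of $j\in\{1,\dots,M\}$;*

*(ii) for each $y\in F$ and each integer $s\ge1$, $\mathcal E(y,s)$ is a path event at $(y,s)$ of probability at least $p/4$.*

*Then, with probability at least $p/2$, there are $y\in F$ and an integer $1\le s\le(M+1)L$ such that $(x,0)\to(y,s)$ and $\mathcal E(y,s)$ occurs.*

*Proof.* By Lemma 3, we can choose $L$ and then $N$ so that
$$\frac{16}{p^2L}\Big(1+2\sum_{t=1}^L\iota(t)\Big)\le\frac14,\qquad(1-e^{-L})^N\le\frac p4.$$

For $y\in F$ and $j\ge1$, let
$$\mathcal U(y,j)=\bigcup_{i=1}^L\mathcal E(y,jL+i).$$
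The number of these $L$ events that occur has mean at least $pL/4$. By (5), its variance is at most $L(1+2\sum_{t=1}^L\iota(t))$. Chebyshev's inequality gives $\mathbb P(\mathcal U(y,j))\ge3/4$.

Let $\mathcal S(y,j)$ be the event that there is no recovery on $\{y\}\times(jL,(j+1)L]$. It is increasing and has probability $e^{-L}$. By Harris's inequality,
$$\mathbb P\big(\mathcal U(y,j)\mid\mathcal S(y,j)\big)\ge3/4.\tag{8}$$

For each $j\in\{1,\dots,M\}$ with $\xi_{jL}^x\cap F\ne\emptyset$, make a *trial* at the first site $y$ of this intersection, in a fixed enumeration of $V$. The trial *succeeds* if $\mathcal S(y,j)$ occurs. Given the marks up to time $jL$, which determine all earlier trials, it succeeds with probability $e^{-L}$. By (i), some trial succeeds with probability at least
$$p-(1-e^{-L})^N\ge3p/4.$$

The event that a trial is made at $(y,j)$ and all earlier trials failed depends only on marks up to time $jL$. It is thus independent of the pair $\mathcal S(y,j),\mathcal U(y,j)$. Sum over the location $(y,j)$ of the first success and use (8). With probability at least $\frac34\cdot\frac{3p}4\ge\frac p2$, there is a first success at some $(y,j)$ and $\mathcal U(y,j)$ occurs.

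On this event, $(x,0)\to(y,jL+i)$ for every $1\le i\le L$, and one of the events $\mathcal E(y,jL+i)$ occurs. ∎

## 4. Extinction from a large set

In this section, assume $\lambda_1<\lambda_2$ and fix $\lambda_0\in(\lambda_1,\lambda_2)$. Probabilities refer to $\lambda_0$ unless stated otherwise.

A *history of height $T$* is a deterministic family $C=(C_t)_{t\in\mathbb R}$ of finite subsets of $V$ that is right-continuous, has finitely many jumps, and is empty for $t\notin[0,T)$.

For $0<t\le T$, the point $(y,t)$ *escapes* $C$ if there is an open path $\gamma$ on $[t,T]$ with $\gamma(t)=y$ and $\gamma(r)\notin C_r$ for all $r\in[t,T]$. Let $e_C(y,t)$ be the probability of this increasing event.

A point $(x,t)$ with $x\in C_{t-}$ is an *exit* of $C$ if either

- $x\notin C_t$ and $(x,t)$ escapes $C$; or
- $(x,t)$ carries an arrow to a site $y$ such that $(y,t)$ escapes $C$.

Escape from time $t$ depends only on later marks. So the expected number of exits is
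$$\operatorname{Cap}(C)=\sum_{(x,t):\,x\in C_{t-}\setminus C_t}e_C(x,t)+\lambda_0\int_0^T\sum_{x\in C_{t-}}\sum_yK(x,y)\,e_C(y,t)\,dt<\infty.\tag{9}$$

**Lemma 5.** *There is $c>0$ such that $\operatorname{Cap}(C)\ge c\|C_0\|$ for every history $C$, of any height.*

*Proof.* A long open path meets many translates of $C$, and leaves each for the last time through an exit. We will find an open path along which exits are not much more frequent than average.

*Step 1: the density of exits.* For $g\in\Gamma$ and $r\in\mathbb R$, let $C^{g,r}_t=gC_{t-r}$. Define its exits as above, with final time $r+T$. For $S\subset V\times\mathbb R$, put
$$\nu(S)=\int_\Gamma\int_{\mathbb R}\#\{\text{exits of }C^{g,r}\text{ in }S\}\,dr\,m(dg).$$
Let $\chi$ be the intensity measure of the exits of $C$. Its total mass is $\operatorname{Cap}(C)$. By invariance, the exits of $C^{g,r}$ have as intensity the image of $\chi$ under $(x,t)\mapsto(gx,t+r)$. For a bounded interval $J$, Fubini's theorem and (2) give
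$$\mathbb E\,\nu(\{y\}\times J)=|J|\int m\{g:gx=y\}\,\chi(dx,dt)\le D|J|\operatorname{Cap}(C).\tag{10}$$

*Step 2: the weight of a path.* Fix an integer $n>T$. For a path $\gamma$ on $[s,n]$, let $w(\gamma)$ be the $m\times\mathrm{Leb}$ measure of
$$\{(g,r):0\le r\le n-T,\ \ \gamma(t)\in C^{g,r}_t\text{ for some }t\in[s,n]\}.$$
This is a deterministic function of $\gamma$. It vanishes when $s=n$, since all these translates are empty at time $n$.

If $s=0$, then for each $r\in[0,n-T]$, (2) gives
$$m\{g:\gamma(r)\in gC_0\}\ge|C_0\cap\Gamma\gamma(r)|\ge\|C_0\|.$$
Therefore
$$w(\gamma)\ge(n-T)\|C_0\|\qquad\text{for every path on }[0,n].\tag{11}$$

Now let $\gamma$ be open on $[s,n]$, let $s<s'\le n$, and suppose that $\gamma$ stays in a set $B$ during $[s,s']$. We claim that
$$w(\gamma)\le w(\gamma|_{[s',n]})+\nu\big(B\times(s,s']\big).\tag{12}$$
Indeed, suppose that $(g,r)$ is counted by $w(\gamma)$ but not by $w(\gamma|_{[s',n]})$. The times $t$ with $\gamma(t)\in C_t^{g,r}$ form a finite union of intervals, closed on the left and open on the right. Their supremum $t^*$ satisfies $s<t^*\le s'$ and $r<t^*\le r+T\le n$. We have $\gamma(t^*-)\in C^{g,r}_{t^*-}$, and $\gamma$ avoids $C^{g,r}$ during $[t^*,r+T]$.

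Thus $(\gamma(t^*-),t^*)$ is an exit of $C^{g,r}$ lying in $B\times(s,s']$. It is of the second kind if $\gamma$ jumps at $t^*$, and of the first kind otherwise. Integrating over $(g,r)$ proves (12).

*Step 3: an open path of small weight.* Let $\theta=\theta(\lambda_0)>0$. Take $L,N$ from Lemma 4 with $p=\theta$, and put $H=(N+1)L$. By (4), choose $R$ so that, for every $x$, with probability at least $1-\theta/8$ the process $\xi^x$ stays in $B_R(x)$ until time $H$. These constants do not depend on $C$ or $n$. Set
$$b=\frac{8DHv(R)}{\theta}\operatorname{Cap}(C).$$
By (10) and Markov's inequality, for every $x$ and $s$,
$$\mathbb P\Big(\nu\big(B_R(x)\times(s,s+H]\big)>b\Big)\le\theta/8.\tag{13}$$

For integers $0\le s<n$, let $\mathcal E(x,s)$ be the event that some open path $\gamma$ on $[s,n]$ starts at $x$ and satisfies
$$w(\gamma)\le b(n-s).$$
For $s\ge n$, let $\mathcal E(x,s)$ be the sure event. All of these are path events. We prove by downward induction on $s$ that
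$$\mathbb P(\mathcal E(x,s))\ge\theta/4\qquad\text{for every }x.\tag{14}$$

Let $s<n$ and assume (14) at all later integer times. Apply Lemma 4, shifted in time by $s$, with $F=V$ and $M=N$. Hypothesis (i) holds because survival has probability at least $\theta$. Together with (13) and the choice of $R$, this shows that with probability at least $\theta/2-\theta/8-\theta/8=\theta/4$ all of the following hold:

- there are $y$ and an integer $s'\in(s,s+H]$ such that $(x,s)\to(y,s')$ and $\mathcal E(y,s')$ occurs;
- every open path from $(x,s)$ stays in $B_R(x)$ until time $s+H$;
- $\nu(B_R(x)\times(s,s+H])\le b$.

If $s'<n$, concatenate an open path from $(x,s)$ to $(y,s')$ with a path witnessing $\mathcal E(y,s')$. By (12), the resulting path has weight at most $b(n-s')+b\le b(n-s)$.

If $s'\ge n$, stop the path from $(x,s)$ to $(y,s')$ at time $n$. By (12), applied with $n$ in place of $s'$, its weight is at most $b\le b(n-s)$.

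In both cases $\mathcal E(x,s)$ occurs. This proves (14).

*Step 4: conclusion.* By (14) with $s=0$, some path on $[0,n]$ has weight at most $bn$. By (11), $(n-T)\|C_0\|\le bn$. Letting $n\to\infty$ gives $b\ge\|C_0\|$. The lemma follows with $c=\theta/(8DHv(R))$. ∎

**Proposition 6.** *Under the assumption of this section, for every $\lambda>\lambda_0$ there is $\kappa>0$ such that*
$$\mathbb P_\lambda(\xi_t^A=\emptyset)\le e^{-\kappa\|A\|}\qquad\text{for all finite }A\text{ and all }t>0.\tag{15}$$

*Proof.* For $u\ge0$, let $\mathbb P^u$ be the law with recovery rate $e^{-u}$ and arrow rates $\lambda_0e^uK$. Fix $A$ and $T>0$, and put
$$\mathcal D=\{\xi_T^A=\emptyset\},\qquad\pi(u)=\mathbb P^u(\mathcal D)>0.$$
On $\mathcal D$, let $X$ be the number of recovery marks whose individual deletion destroys $\mathcal D$. Let $\mathcal D(x,y,t)$ be the event that $\mathcal D$ occurs but is destroyed by adding an arrow from $x$ to $y$ at time $t$. Define
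$$I(u)=\mathbb E^u[X;\mathcal D]+\lambda_0e^u\int_0^T\sum_{x,y}K(x,y)\,\mathbb P^u(\mathcal D(x,y,t))\,dt.$$

Take finite sets $V_k\uparrow V$ containing $A$, and define $\pi_k,I_k$ in the same way for the process restricted to $V_k$. Russo's formula for finite Poisson processes, together with the Mecke formula [11, Chapters 19 and 4], gives $-\pi_k'(u)=I_k(u)$.

Every path uses finitely many sites. So the indicators defining $\pi_k$ and $I_k$ converge pointwise to those defining $\pi$ and $I$. Integrating $I_k/\pi_k$ and applying Fatou's lemma yields
$$-\log\pi(u)\ge\int_0^u\frac{I(s)}{\pi(s)}\,ds.\tag{16}$$

To bound $I(u)$, realize $\mathbb P^u$ as the law of the splice $\omega''$ along $A$ of independent samples $\omega,\omega'$. Put $C_t=\xi_t^A(\omega)=\xi_t^A(\omega'')$ for $t\ge0$, and $C_t=\emptyset$ for $t<0$. Then $C$ is independent of $\omega'$. On $\mathcal D$, it is a history of height $T$ with $C_0=A$.

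A path that escapes $C$ in $\omega'$ is also open in $\omega''$, since it sees only marks of $\omega'$. This has two consequences on $\mathcal D$.

- If $x\in C_{t-}\setminus C_t$, then $(x,t)$ is a recovery mark of $\omega''$. If $(x,t)$ escapes $C$ in $\omega'$, deleting this mark destroys $\mathcal D$.
- For almost every $t$, if $x\in C_{t-}$ and $(y,t)$ escapes $C$ in $\omega'$, then adding an arrow from $x$ to $y$ at time $t$ destroys $\mathcal D$.

Escape is increasing, so it is at least as likely under $\mathbb P^u$ as under $\mathbb P^0=\mathbb P_{\lambda_0}$. Condition on $\omega$, and use (9) and Lemma 5:
$$I(u)\ge\mathbb E^u[\operatorname{Cap}(C);\mathcal D]\ge c\|A\|\,\pi(u).$$
By (16), $\pi(u)\le e^{-cu\|A\|}$.

Finally, take $u=\frac12\log(\lambda/\lambda_0)$. Rescaling time gives $\pi(u)=\mathbb P_\lambda(\xi^A_{e^{-u}T}=\emptyset)$. Since $T$ was arbitrary, (15) holds with $\kappa=cu$. ∎

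## 5. A finitely supported subsolution

The next lemma is the counterpart of the localization in [3]. It is the only place where (1) is used. The constant $a$ must be, and is, independent of $L$ and $M$.

**Lemma 7.** *Suppose that (15) holds at a parameter $\lambda$. There is $a\in(0,1]$ such that, for all integers $L,M\ge1$, some finite nonempty $F\subset V$ satisfies*
$$\frac1M\sum_{j=1}^M\mathbb P_\lambda(\xi_{jL}^x\cap F\ne\emptyset)\ge a\qquad\text{for every }x\in F.\tag{17}$$

*Proof.* Choose $R_0$ so that every ball of radius $R_0$ meets every orbit. Put
$$\delta=\min_x\mathbb P(\xi_1^x=\emptyset)>0,\qquad a=\min\Big\{1,\frac{\kappa\delta}{7v(R_0)}\Big\}.$$
Fix $L,M$, and suppose that no finite nonempty set satisfies (17).

*Truncation.* By (4), choose $R\ge R_0$ such that $\mathbb P(\xi_{jL}^x\not\subset B_R(x))\le a/2$ for all $x$ and all $j\le M$. Take $\Lambda$ from (1) with $\varepsilon=a/2$. Then
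$$\sum_{x\in\Lambda}\mathbb P(\xi_{jL}^x\not\subset\Lambda)\le a|\Lambda|\qquad(1\le j\le M).\tag{18}$$
At least half of the sites $x\in\Lambda$ have $B_{R_0}(x)\subset\Lambda$. Each such ball meets every orbit, and each site lies in at most $v(R_0)$ of these balls. Hence
$$\|\Lambda\|\ge\frac{|\Lambda|}{2v(R_0)}.\tag{19}$$

*Ordering.* By assumption, every nonempty subset of $\Lambda$ contains a site at which (17) fails for that subset. Removing such sites one at a time enumerates $\Lambda$ as $x_1,\dots,x_k$ so that, with $\Lambda_i=\{x_i,\dots,x_k\}$,
$$\frac1M\sum_{j=1}^M\mathbb P(\xi_{jL}^{x_i}\cap\Lambda_i\ne\emptyset)<a\qquad(1\le i\le k).$$
Summing over $i$, we find a time $t=jL\ge1$ with
$$\sum_{i=1}^k\mathbb P(\xi_t^{x_i}\cap\Lambda_i\ne\emptyset)\le a|\Lambda|.\tag{20}$$

*Symmetry.* For $1\le i\le k$, consider the increasing events
$$\mathcal A_i=\{\xi_t^{x_i}\cap\Lambda_i\ne\emptyset\},\qquad\mathcal B_i=\{x_i\in\xi_t^{\Lambda_i}\},\qquad\mathcal C_i=\{\xi_t^{x_i}\not\subset\Lambda\}.$$
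By (3), $\mathbb P(\mathcal B_i)=\mathbb P(\mathcal A_i)$. By (18) and (20), the probabilities of these $3k$ events sum to at most $3a|\Lambda|$. Each has probability at most $1-\delta$, because $\mathcal A_i$ and $\mathcal C_i$ require survival until time $1$.

If none of them occurs, then $\xi_t^\Lambda=\emptyset$. To see this, suppose that $(x_i,0)\to(y,t)$. If $y\notin\Lambda$, then $\mathcal C_i$ occurs. If $y=x_l$ with $l\ge i$, then $\mathcal A_i$ occurs. If $y=x_l$ with $l<i$, then $\mathcal B_l$ occurs.

Harris's inequality and the bound $1-z\ge e^{-z/\delta}$, valid for $0\le z\le1-\delta$, now give
$$\mathbb P(\xi_t^\Lambda=\emptyset)\ge e^{-3a|\Lambda|/\delta}.$$
On the other hand, (15) and (19) give
$$\mathbb P(\xi_t^\Lambda=\emptyset)\le e^{-\kappa|\Lambda|/(2v(R_0))}.$$
Thus $a\ge\kappa\delta/(6v(R_0))$, contrary to the choice of $a$. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

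Suppose that $\lambda_1<\lambda_2$, and choose
$$\lambda_1<\lambda_0<\lambda<\lambda_2.$$
We work at the parameter $\lambda$. By Proposition 6, Lemma 7 applies and provides a constant $a$.

Put $p=a/2$ and take $L,N$ from Lemma 4. Then choose an integer $M\ge2N/a$, and a finite nonempty set $F$ satisfying (17).

For $x\in F$, let $Y$ be the number of $j\in\{1,\dots,M\}$ with $\xi_{jL}^x\cap F\ne\emptyset$. Then
$$aM\le\mathbb EY\le\frac{aM}2+M\,\mathbb P(Y\ge aM/2).$$
Hence $\mathbb P(Y\ge N)\ge p$. So hypothesis (i) of Lemma 4 holds for every $x\in F$.

Define
$$p_n=\min_{x\in F}\mathbb P\big(\xi_t^x\cap F\ne\emptyset\text{ for some }t\ge n\big).$$
We show by induction that $p_n\ge p/2$ for every integer $n\ge0$. Clearly $p_0=1$.

Suppose that $p_n\ge p/2$. For $y\in F$, let $\mathcal E(y,s)$ be the event that an open path leads from $(y,s)$ to $F\times[s+n,\infty)$. This is a path event of probability at least $p_n$, so hypothesis (ii) holds. By Lemma 4, for each $x\in F$, with probability at least $p/2$ there are $y\in F$ and $s\ge1$ such that $(x,0)\to(y,s)$ and $\mathcal E(y,s)$ occurs. On this event, $\xi^x$ meets $F$ at some time $t\ge n+1$. Thus $p_{n+1}\ge p/2$.

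Letting $n\to\infty$, we find that for $x\in F$, with probability at least $p/2$, the process $\xi^x$ meets the finite set $F$ at arbitrarily large times. By the recurrence property in §2, it survives locally. This contradicts $\lambda<\lambda_2$. ∎

### Proof of Corollary 2

The deductions of (a) and (b) from local survival are standard; compare Salzano and Schonmann [17].

**(a)** Let $\mathcal R$ be the event that every finite set is fully infected at arbitrarily large times. By Theorem 1 and the recurrence property, $\mathcal R$ has positive probability from each starting site. There are finitely many orbits, so these probabilities are bounded below by some $c'>0$. The Markov property gives
$$\mathbb P\big(\mathcal R\mid\xi_s^A,\ s\le t\big)\ge c'\,\mathbf 1\{\xi_t^A\ne\emptyset\}.$$
By Lévy's zero–one law, $\mathcal R$ occurs almost surely on survival.

**(b)** Let $\rho$ be stationary. For finite $A$, put $f(A)=\rho\{\eta:\eta\cap A\ne\emptyset\}$. The function $f$ is increasing, with supremum $\alpha=1-\rho(\{\emptyset\})$.

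By (3) and stationarity, $f(\xi_t^A)$ is a bounded martingale. Its limit is $0$ on extinction and, by (a), is $\alpha$ on survival. Therefore
$$f(A)=\alpha\,\mathbb P(\xi^A\text{ survives})=\alpha\,\bar\nu\{\eta:\eta\cap A\ne\emptyset\}.$$
These probabilities determine $\rho$, so $\rho=\alpha\bar\nu+(1-\alpha)\delta_\emptyset$.

**(c)** The limit exists because $t\mapsto\max_x\mathbb E|\xi_t^x|$ is submultiplicative. Fix a site $o$ and $\sigma>1$ with $|B_n(o)|\ge\sigma^n$ for all $n$. Write $\theta=\theta(\lambda)$, and choose an integer $R$ with $\theta\sigma^R\ge4$.

By (a), there is $T$ such that, whenever $y\in B_R(x)$, the process $\xi^x$ infects $y$ by time $T$ with probability at least $\theta/2$. Here we use that there are finitely many such pairs $(x,y)$ modulo $\Gamma$. By the strong Markov property, $\xi^o$ infects each site of $B_{nR}(o)$ by time $nT$ with probability at least $(\theta/2)^n$.

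A newly infected site stays infected for one time unit with probability $e^{-1}$. Hence
$$\int_0^{nT+1}\mathbb E|\xi_t^o|\,dt\ge e^{-1}(\theta/2)^n\sigma^{nR}\ge e^{-1}2^n,$$
and the exponential growth rate is positive. ∎
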